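# High Accuracy Multi-Commodity Flow in Current Matrix Multiplication Time

Claude

*Autonomous unpublished manuscript*

## Abstract

The fastest known high-accuracy algorithm for $k$-commodity flow, due to van den Brand and Zhang, takes $\tilde O(k^{2.5}\sqrt m\,n^{\omega-1/2})$ time on graphs with $n$ vertices and $m$ edges. For constant $k$ and the current bound $\omega\le 9/4$, this is about $n^{9/4}$ on sparse graphs and $n^{11/4}$ on dense ones.

We remove the dependence on $m$. For every constant $\delta>0$, we give a randomized algorithm that solves minimum cost $k$-commodity flow with polynomially bounded data and inverse polynomial error in $k^{O(1)}n^{9/4+\delta}$ time. Dense instances thus cost essentially what sparse ones do, and sparse instances are as hard as sparse linear programs. The algorithm combines an $\tilde O(\sqrt n)$-iteration interior point method, which needs only a crude preconditioner, with a pruning procedure that keeps this preconditioner nearly unchanged from one iteration to the next.

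## 1 Introduction

In the multi-commodity flow problem, $k$ flows share the edge capacities of a directed graph. One either maximizes the total amount sent between $k$ source-sink pairs, or meets given demands at minimum cost. An algorithm has *high accuracy* if its running time is polylogarithmic in the inverse error.

A single commodity can be routed in almost-linear time [CKL+22]. Two commodities already encode general linear programs [Ita78, DKZ22], and the linear systems they produce encode general linear systems [KZ20]. These reductions create sparse graphs, so they suggest a cost of about $n^\omega$ but do not explain any further cost on dense graphs. Van den Brand and Zhang [BZ23] showed that graph techniques help in the dense case. Their bound still exceeds $n^\omega$ by a factor $\sqrt{m/n}$, because their interior point method (IPM) takes about $\sqrt m$ iterations. This leaves the question:

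> *Is multi-commodity flow any harder on dense graphs than on sparse graphs with the same number of vertices?*

We show that, for a constant number of commodities and current bounds on matrix multiplication, the sparse-graph running time can be achieved on all graphs.

### 1.1 High Accuracy Results

Graphs have no parallel edges, and we count arithmetic operations on real numbers. Multiplying an $n\times n$ matrix by an $n\times n^\theta$ matrix takes $n^{\omega(1,1,\theta)+o(1)}$ operations. Put
$$\mathcal T(n)=n^{9/4}+n^{\omega}+n^{\omega(1,1,3/4)+1/8}.$$
It is known that $\omega(1,1,\theta)\le 1+\theta+1/(4\theta)$ for $\theta\ge1/2$ [Ope26, Uzn26, ABZ26]. Hence $\omega\le9/4$ and $\omega(1,1,3/4)\le 25/12$, which gives $\mathcal T(n)=O(n^{9/4})$.

**Theorem 1.1.** Fix $\delta>0$. Given an $n$-vertex graph with integer capacities at most $U$ and $k$ source-sink pairs, we can compute with high probability a feasible multi-commodity flow whose throughput is within $\epsilon$ of the maximum, in time
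$$k^{O(1)}\,n^{\delta}\,\mathcal T(n)\,\log^{O_\delta(1)}(nkU/\epsilon).$$

**Theorem 1.2.** Fix $\delta>0$. Consider a feasible $k$-commodity instance on an $n$-vertex graph with incidence matrix $\mathbf B$, integer capacities $u\in[0,U]^E$, integer costs $c_i\in[-C,C]^E$ and integer demands $d_i\in[-U,U]^V$. With high probability we can compute flows $f_1,\dots,f_k\ge0$ with
$$\sum_i f_i\le u,\qquad \sum_i c_i^\top f_i\le \mathrm{OPT}+\epsilon,\qquad \sum_i\|\mathbf B^\top f_i-d_i\|_1\le\epsilon$$
in time
$$k^{O(1)}\,n^{\delta}\,\mathcal T(n)\,\log^{O_\delta(1)}(nkCU/\epsilon).$$
The exponent of $k$ does not depend on $\delta$.

The table compares bounds for constant $k$ and polynomially bounded $C,U,1/\epsilon$. It uses current matrix multiplication and omits factors $n^\delta$.

| Algorithm | Time | $m=n^{3/2}$ | $m=n^2$ |
|---|---|---|---|
| [CLS19] | $m^{9/4}$ | $n^{27/8}$ | $n^{9/2}$ |
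| [KV96] | $\sqrt m\,n^2$ | $n^{11/4}$ | $n^{3}$ |
| [BZ23] | $\sqrt m\,n^{7/4}$ | $n^{5/2}$ | $n^{11/4}$ |
| This paper | $n^{9/4}$ | $n^{9/4}$ | $n^{9/4}$ |

The improvement is polynomial whenever $m\ge n^{1+\Omega(1)}$ and $k\le n^{o(1)}$. It does not depend on the recent progress in matrix multiplication: with the exponents available to [BZ23], the dense case improves from $n^{2.873}$ to $n^{2.373}$. By [DKZ22], lowering our exponent $9/4$ for $k=2$ would solve polynomially bounded linear programs with $N$ nonzeros in $N^{9/4-\Omega(1)}$ time. We know of no such algorithm.

In three respects our result is weaker than [BZ23]. It is randomized, its power of $k$ is larger, and so is its power of $\log(CU/\epsilon)$.

### 1.2 Techniques

**Fewer iterations.** Lee and Sidford [LS14, LS19] weight the barrier by leverage scores and solve linear programs in about $\sqrt{\mathrm{rank}}$ iterations. The capacity constraints give the multi-commodity program rank more than $m$. We instead treat each edge as one simplex and sum its leverage scores over several ordinary graphs. The resulting weights have total $\tilde O(n)$ and define a strongly monotone map. Monotonicity lets us follow the path with a preconditioner that is only a polylogarithmic approximation.

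**Solving linear systems.** To spend less than $n^2$ time per iteration, we maintain the inverse of a sparse preconditioner under low-rank updates. Many light edges can change in a single iteration, and they do so adaptively. We prove that a graph sparsifier can be repaired with a number of modifications proportional to the total *weight* of the changed edges.

**Heavy hitters.** We cannot read all edges in every iteration. We read them once every $n^{1/4}$ iterations, and in between track only those reported by a heavy hitter data structure.

### 1.3 Related Work

The closest work is [BZ23]. From it and from [KV96, KZ20] we take the view of the Newton system as a sum of Laplacians, one for each pair of commodities. Like [BZ23], we use the heavy hitter structure of [BLN+20]. Low-accuracy algorithms are much faster; see [CGS25] and its references. Other high-accuracy results concern different objectives [CY23] or graphs with small separators [DGL+23].

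**Weighted paths.** Our weights are a regularized, block form of the Lewis weights of [LS19]. Regularization, steps bounded in a mixed norm, and centrality conditions that involve only leverage scores appear in [LS19, BLSS20, BLL+21]. The exponential potential and the sampled right-hand side follow [LS14, CLS19]. Keeping a second, unconstrained copy of a variable is the idea behind operator splitting [Spi83]. Dong, Lee and Ye [DLY21] asked whether dynamic weights extend to blocks of dimension greater than one; we handle the simplex blocks that arise here. Song and Zhang [SZ26] extend the Lee–Sidford barrier to semidefinite programs. Their parameter counts all equality constraints, which here include the $m$ capacities.

**Sparsifiers.** Inverse maintenance through sampling goes back to [LS15], and we batch updates as in [CLS19]. Our repair step plays the role of expander pruning [SW19]. It uses the spectral filtering of robust statistics, in the Schatten norm form of [JLT20]. Sparsifiers for adaptive updates are given in [BBG+22, ASR26]. Their costs are charged per updated edge, which is too much for our purpose.

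### 1.4 Organization

Section 2 sets up the linear program and outlines the algorithm. Section 3 analyzes the IPM. Section 4 maintains the preconditioner and Section 5 maintains the iterates. Section 6 proves Theorems 1.1 and 1.2.

### 1.5 Preliminaries

Let $M=nkCU/\epsilon$, where $C,U\ge1\ge\epsilon$. By decreasing $\epsilon$ we may assume that $M$ exceeds any given constant depending on $\delta$. Let $\Delta$ be a power of two of size about $M^{c_0}$, for a large absolute constant $c_0$, and let $\Lambda=\ln\Delta$.

From now on $\tilde O$ hides factors $k^{O(1)}\Lambda^{O_\delta(1)}$. The phrase *with high probability* (w.h.p.) means with probability at least $1-\Delta^{-\Omega(1)}$; each individual random subroutine is run with failure probability $\Delta^{-10}$. Vector operations are entrywise. We write $a\approx_\theta b$ if $\exp(-\theta)b\le a\le\exp(\theta)b$, and likewise for the Loewner order. Also $\|z\|_L^2=z^\top Lz$.

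The *leverage score* of an edge is its conductance times its effective resistance. We use the following known results.

- **(F1)** Laplacian systems can be solved to relative error $\theta$ in nearly linear time times $\log(1/\theta)$ [ST04]. We take $\theta=\Delta^{-\Lambda^2}$. This is far below the slack in our inequalities, and we do not mention it again.
- **(F2)** Keep each edge independently with probability at least $\min\{1,c\Lambda\sigma_e/\theta^2\}$, where $\sigma_e$ is its leverage score and $c$ is a large constant. Divide kept conductances by these probabilities. W.h.p. the new Laplacian $\hat L$ satisfies $\hat L\approx_\theta L$ [SS11, Tro12].
- **(F3)** A random projection to dimension $O(\Lambda/\theta^2)$ w.h.p. preserves the lengths of $\Delta^{O(1)}$ given vectors up to $\approx_\theta$. In particular, after $\tilde O(\theta^{-2})$ Laplacian solves, any effective resistance can be estimated to this accuracy in $\tilde O(\theta^{-2})$ time [SS11].
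- **(F4)** A sum $X$ of independent mean-zero vectors, each of norm at most $b$ and with total variance $\mathcal V$, has norm $O(\sqrt{\mathcal V\Lambda}+b\Lambda)$ w.h.p. [Tro12]. For scalars, $\mathbb E\exp(tX)\le\exp(t^2\mathcal V)$ whenever $|t|b\le1$.
- **(F5)** There is a deterministic data structure for a graph with edge multipliers $g_e\in\{0\}\cup[\Delta^{-2},\Delta^2]$ [BLN+20; BZ23, Appendix B]. It initializes in $\tilde O(m^{1+o(1)})$ time and changes one multiplier in $\tilde O(m^{o(1)})$ amortized time. Given $z$ and $\theta$, it lists all edges with $|g_e(\mathbf Bz)_e|>\theta$ in time $m^{o(1)}\tilde O(n+\theta^{-2}\sum_eg_e^2(\mathbf Bz)_e^2)$.

## 2 Technical Overview

### 2.1 $k$-Commodity LP

Delete edges of capacity zero. Add a *ground* vertex $o$ and *ground edges* $(v,o),(o,v)$ for all $v\in V$; their capacities and costs are set in Section 6. From now on $E$ includes these edges. Let $b_e\in\mathbb R^V$ be the incidence vector of $e$ with the entry of $o$ removed, and let $\mathbf B$ have rows $b_e^\top$. Laplacians of connected graphs are then positive definite.

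Let $I=\{0,\dots,k\}$, where commodity $0$ is the unused capacity. The program is
$$\min c^\top x\quad\text{subject to}\quad x\ge0,\quad \sum_{i\in I}x_{e,i}=u_e\ \ (e\in E),\quad \sum_e x_{e,i}b_e=d_i\ \ (i\ge1).$$
A *slack* is a vector of the form $s_{e,i}=c_{e,i}+z_e-b_e^\top y_i$ with $y_0=0$. For any slack and any feasible $x,x'$,
$$s^\top(x-x')=c^\top(x-x').\tag{1}$$

A *pair* is $p=(i,j)$ with $0\le i<j\le k$. Let $\pi_p\in\mathbb R^I$ have entry $+1$ at $i$, entry $-1$ at $j$, and zeros elsewhere. Adding a multiple of $\pi_p$ to $x_e$ trades one commodity for another and preserves the capacity constraint.

For potentials $h=(h_1,\dots,h_k)\in\mathbb R^{kV}$, put $h_0=0$ and $h_p=h_i-h_j$. For a family of demands $r_p\in\mathbb R^V$, put $\mathcal C(r)=\sum_p\pi_p\otimes r_p$. In Kronecker products we drop coordinate $0$ of $\pi_p$. Thus $\mathcal C(r)^\top h=\sum_pr_p^\top h_p$.

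### 2.2 Robust IPM and Algebraic Techniques

We keep $xs\approx\mu w$ for weights $w$ of total $\tilde O(n)$. The weights are computed from a *reference slack* $\hat s$, which is unconstrained and moves by a local rule. A potential function forces $s\approx\hat s$ and $x\approx\mu w/\hat s$.

The two requirements interact through one cross term in the derivative of the potential. The primal step cancels this term up to an error, and a sufficiently long dual step pays for the error. This works with any approximate Newton matrix, at a cost polynomial in the approximation factor. Our Newton matrix is $\sum_p\pi_p\pi_p^\top\otimes\tilde L_p$ with sparse Laplacians $\tilde L_p$, and we apply its inverse only to vectors with $\tilde O(n^{3/4})$ nonzeros.

### 2.3 Single-Commodity Techniques

During $B$ iterations, the edges that change by a constant factor have total weight $O(B^2)$. We want the sparsifiers to change in only $\tilde O(B^2)$ edges. The tool is a truncation: if all conductances are measured on one scale, a Gaussian kernel caps the energy of each edge at its weight. Deleting light edges then cannot invalidate many edges of the sparsifier. To make this available on every scale, the weights sum leverage scores over graphs whose conductances are capped at each power of two.

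All remaining work concerns one pair of commodities at a time, so Laplacian solvers and graph heavy hitters apply.

## 3 Interior Point Method

### 3.1 Structure of the IPM

Besides $x$, $s$ and the path parameter $\mu$, the state contains a reference slack $\hat s\in\mathbb R_{>0}^{E\times I}$, trial weights $q\in\mathbb R^E_{>0}$, and an *excess* $\iota_p\in\mathbb R^V$ for each pair. The demands are violated by exactly $\mathcal C(\iota)$.

**Weights.** Let $\eta=1/((k+1)\Lambda)$, and let $\mathcal R$ be the set of powers of two in $[1/\Delta,\Delta]$. A *layer* is $\nu=(p,\rho)$ with $p=(i,j)$ a pair and $\rho\in\mathcal R$. Define
$$\psi_{\nu,e}=\hat s_{e,i}+\hat s_{e,j}+\rho,\qquad \gamma_{\nu,e}=\frac{q_e}{\psi_{\nu,e}^2}\Big(q_e\prod_{l\in I}\hat s_{e,l}^2\Big)^{-\eta}.$$
Let $L_\nu$ be the Laplacian with conductances $\gamma_\nu$, and let $\sigma_{\nu,e}$ be its leverage scores. Put $a_{\nu,e,l}=\hat s_{e,l}/\psi_{\nu,e}$ for $l\in\{i,j\}$ and $a_{\nu,e,l}=0$ otherwise.

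Let $\zeta_e=\zeta_0$ on ground edges and $\zeta_e=\zeta_0/n$ on all others, with $\zeta_0$ fixed below. The weights are
$$\tau_e=\zeta_e+\sum_\nu\sigma_{\nu,e},\qquad w_{e,l}=\zeta_e+\sum_\nu(\eta+a_{\nu,e,l})\,\sigma_{\nu,e}.$$
Then $\eta\tau_e\le w_{e,l}\le2\tau_e$. The leverage scores of each layer sum to $n$, so $W=\sum_e\tau_e=O((\zeta_0+k^2\Lambda)n)$ does not depend on the state.

The *residual* $v=(v^x,v^s,v^q)$ is
$$v^x=\frac{x\hat s}{\mu w}-1,\qquad v^s=\frac s{\hat s}-1,\qquad v^q=\ln\frac q\tau .$$
A state is *centered* if all entries of $v$ lie in $[-\epsilon_0,\epsilon_0]$. It is *bounded* if all entries of $\hat s$ and $q$ lie in $[4/\Delta,\Delta/4]$.

**Parameters.** Let $A=\Lambda^{O(1/\delta)}$ be the approximation factor of Theorem 4.1, and let $\kappa=k\Lambda A$. The symbol $\lesssim$ hides factors $\kappa^{O(1)}$ with absolute exponents. Lemma 3.4 fixes three parameters $K,1/\vartheta,\Xi\lesssim1$. We then set $\epsilon_0=\kappa^{-c_1}$, where $c_1$ is sufficiently large compared with all exponents hidden by $\lesssim$. Those exponents never depend on $c_1$. Finally,
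$$\lambda=\Lambda^2/\epsilon_0,\qquad \epsilon_1=\epsilon_0/\lambda,\qquad \alpha=\epsilon_1^2,\qquad \zeta_0=\epsilon_1^{-2},\qquad N=n^{3/4}.$$

**Views.** A *view* of the state consists of $\bar s\approx_{\epsilon_1}\hat s$, $\bar w\approx_{\epsilon_1}w$, $\bar\tau\approx_{\epsilon_1}\tau$, $\bar\mu\approx_{\epsilon_1}\mu$, and $\bar v$ with entries within $\epsilon_1$ of those of $v$. For $p=(i,j)$ it defines
$$\bar\psi_{p,e}=\bar s_{e,i}+\bar s_{e,j},\qquad \bar\gamma_{p,e}=\bar\tau_e/\bar\psi_{p,e}^2,\qquad \bar L_p=\sum_e\bar\gamma_{p,e}b_eb_e^\top.$$
We also write $\bar\psi_{(p,\rho),e}=\bar\psi_{p,e}+\rho$.

For a vector $y$ with one block $y_e$ per edge, $|y_e|$ is the Euclidean norm of the block, $\|y\|_\tau^2=\sum_e\bar\tau_e|y_e|^2$, and $\|y\|_\infty=\max_e|y_e|$. "Both norms" refers to these two.

Let $\bar{\mathsf w}=(\bar w,\bar w,\frac{1-\eta}2\bar\tau)$, indexed like $v$. The inner product $\langle\cdot,\cdot\rangle$ is weighted by $\bar{\mathsf w}$. Its norm agrees with $\|\cdot\|_\tau$ up to a factor $\kappa^{O(1)}$.

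**Algorithm 1 (one iteration).**

1. Obtain a view.
2. Obtain Laplacians with $\bar L_p/A\preceq\tilde L_p\preceq A\bar L_p$. Let $\tilde H=\sum_p\pi_p\pi_p^\top\otimes\tilde L_p$.
3. Let $\Gamma=\operatorname{sign}(\bar v)\exp(\lambda|\bar v|)/\bar{\mathsf w}$ entrywise, with $\operatorname{sign}(0)=1$. Edge $e$ has *class* $j$ if $2^j\le|\Gamma_e|<2^{j+1}$. For such an edge set $g_e=\beta_j\Gamma_e$, where $\beta_j=\min\{\beta,\Xi2^{-j}\}$. Choose $\beta$ so that $\|g\|_\tau=1$. Write $g=(g^x,g^s,g^q)$, and put $\dot s=-g^x+\vartheta g^s$ and $\dot q=-g^q$.
4. Let $i_e$ minimize $\bar s_{e,i}$. Put
$$f_{e,i}=\frac{\bar w_{e,i}\,g^s_{e,i}}{\bar s_{e,i}},\qquad \xi_e=\frac{\bar s_{e,i_e}}{\bar\tau_e}\sum_if_{e,i}.$$
Let $f_{p,e}=f_{e,i}$ if $p=(i,i_e)$, let $f_{p,e}=-f_{e,i}$ if $p=(i_e,i)$, and let $f_{p,e}=0$ otherwise. Put $r_p=\sum_ef_{p,e}b_e$.
5. Keep each edge independently with probability $\mathrm{pr}_e=\min\{1,N\bar\tau_e(|g_e|^2+1/n)\}$. Put
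$$\tilde r_p=\sum_{e\text{ kept}}\frac{f_{p,e}b_e}{\mathrm{pr}_e},\qquad h=\tilde H^{-1}\mathcal C(\tilde r),\qquad r'_p=r_p-\tilde r_p+\tilde L_ph_p.$$
6. Choose any $\varphi_p$ for which $\iota_p^+=\iota_p+\alpha\bar\mu(\bar L_p\varphi_p-r'_p)$ satisfies $\|\iota^+_p\|_{\bar L_p^{-1}}\le\epsilon_0\alpha\mu$.
7. Set $\iota\leftarrow\iota^+$, $\hat s\leftarrow\hat s\exp(\alpha\dot s)$, $q\leftarrow q\exp(\alpha\dot q)$, and
$$x_e\leftarrow x_e+\alpha\bar\mu\sum_p(\bar\gamma_{p,e}b_e^\top\varphi_p-f_{p,e})\pi_p,$$
$$s_{e,i}\leftarrow s_{e,i}-\alpha K\big(\bar s_{e,i_e}\xi_e+b_e^\top(h_i-h_{i_e})\big).$$
Multiply or divide $\mu$ by $\exp(\epsilon_0\alpha/\sqrt W)$.

In line 3, a suitable $\beta$ exists because $\|g\|_\tau$ grows continuously from $0$ to more than $1$. Line 7 preserves the capacity equations and keeps $s$ a slack. Since $\mathcal C(r')=\mathcal C(r)$, the demand violation remains $\mathcal C(\iota)$.

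**Theorem 3.1.** Start with a feasible $x$, with $\iota=0$, and with all entries of $v$ at most $1/\lambda$ in absolute value. Run at most $\Delta$ iterations. Between two of them, allow one change of $s$ that moves each entry of $v$ by at most $1/\lambda$. W.h.p. the following hold for as long as the states are bounded.

- (i) The state is centered.
- (ii) The norms $\|r'_p\|_{\bar L_p^{-1}}$, $\|h_p\|_{\bar L_p}$ and $\|\varphi_p\|_{\bar L_p}$ are $\tilde O(n^{1/8})$.
- (iii) Both norms of $(\dot s,\dot q)$ are $\lesssim1$. In one iteration, the logarithms of the entries of $\hat s,q,w,\tau$ change by at most $\epsilon_1$.

### 3.2 Norm Bounds

Throughout this subsection the state is centered and bounded.

**Lemma 3.2.**

- (a) We have $\gamma_{\nu,e}=\Theta(\tau_e/\psi_{\nu,e}^2)$ and $b_e^\top L_\nu^{-1}b_e=O(\psi_{\nu,e}^2)$.
- (b) For $z\in\mathbb R^V$, both norms of $(b_e^\top z/\bar\psi_{p,e})_e$ are $O(\|z\|_{\bar L_p})$.
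- (c) We have $|f_{p,e}|=O(\bar\tau_e|g_e|/\bar\psi_{p,e})$, $|\xi_e|\lesssim|g_e|$, and $\|r_p\|_{\bar L_p^{-1}}=O(1)$.
- (d) For all $h'$ and all families $(z_p)$,
$$\|h'_p\|_{\bar L_p}+\|\tilde L_ph'_p\|_{\bar L_p^{-1}}\lesssim\|h'\|_{\tilde H},\qquad \|\mathcal C(z)\|_{\tilde H^{-1}}\lesssim\max_p\|z_p\|_{\bar L_p^{-1}}.$$

*Proof.* By boundedness, the factor with exponent $-\eta$ in $\gamma_{\nu,e}$ lies in $[\exp(-3),\exp(3)]$. Together with $q\approx_{\epsilon_0}\tau$ and $\sigma_{\nu,e}\le\tau_e$, this gives (a).

The Laplacian of layer $(p,1/\Delta)$ is within a constant factor of $\bar L_p$. So (a) and Cauchy–Schwarz give the $\infty$-norm bound in (b). The $\tau$-norm equals $\|z\|_{\bar L_p}$.

For (c), use $\bar s_{e,i}\ge\bar s_{e,i_e}$, and note that $\|r_p\|^2_{\bar L_p^{-1}}\le\sum_ef_{p,e}^2/\bar\gamma_{p,e}$. Part (d) follows from line 2, from $\|h'\|_{\tilde H}^2=\sum_p\|h'_p\|_{\tilde L_p}^2$, and from $\mathcal C(z)^\top h'=\sum_pz_p^\top h'_p$. ∎

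Let $\mathcal N$ be the Jacobian of the map $(\ln\hat s,\ln q)\mapsto(\ln(\hat s/w),\ln(q/\tau))$. We index its outputs like $(v^x,v^q)$.

**Lemma 3.3 (Monotonicity).** Evaluate $\mathcal N$ at any point where $w\approx_{2\epsilon_1}\bar w$ and $\tau\approx_{2\epsilon_1}\bar\tau$. Then $\mathcal N=\mathcal N^{\rm loc}+\mathcal N^{\rm far}$, where $\mathcal N^{\rm loc}$ is block diagonal with one block per edge, and for all $y$:

- (a) $|(\mathcal N^{\rm loc}y)_e|\lesssim|y_e|$, and both norms of $\mathcal N^{\rm far}y$ are $\lesssim\|y\|_\tau$;
- (b) $\langle y,\mathcal Ny\rangle\ge\frac\eta8\|y\|_\tau^2$, and the same holds for $\mathcal N^{\rm loc}$.

*Proof.* Write $y=(\phi,\chi)$ for the directions of $\ln\hat s$ and $\ln q$. The derivative of $\ln\gamma_\nu$ is
$$\ell_\nu=(1-\eta)\chi-2t_\nu,\qquad\text{where } t_{\nu,e}=\sum_l(\eta+a_{\nu,e,l})\phi_{e,l}.$$
Let $P_\nu$ be the orthogonal projection onto the column space of $\operatorname{Diag}(\gamma_\nu)^{1/2}\mathbf B$. The derivative of $\sigma_\nu$ is $J_\nu\ell_\nu$, where $J_\nu=\operatorname{Diag}(\sigma_\nu)-P_\nu\circ P_\nu$. The entrywise square $P_\nu\circ P_\nu$ is positive semidefinite and nonnegative, with row sums $\sigma_\nu$. Hence $0\preceq J_\nu\preceq\operatorname{Diag}(\sigma_\nu)$.

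Differentiating gives
$$w_{e,l}(\mathcal Ny)^x_{e,l}=w_{e,l}\phi_{e,l}-\sum_\nu\Big[(\eta+a_{\nu,e,l})(J_\nu\ell_\nu)_e+\sigma_{\nu,e}a_{\nu,e,l}(\phi_{e,l}-a_{\nu,e}^\top\phi_e)\Big],$$
$$\tau_e(\mathcal Ny)^q_e=\tau_e\chi_e-\sum_\nu(J_\nu\ell_\nu)_e.$$
Define $\mathcal N^{\rm loc}$ by replacing $J_\nu$ with $\operatorname{Diag}(\sigma_\nu)$. Its bound in (a) follows from $w_{e,l}\ge\eta\tau_e$.

For $\mathcal N^{\rm far}$, fix a layer. Cauchy–Schwarz gives
$$((P\circ P)\ell)_e^2\le\sigma_e\sum_{e'}P_{ee'}^2\ell_{e'}^2.$$
Since $P_{ee'}^2\le\sigma_e\sigma_{e'}$, this is at most $\sigma_e^2\sum_{e'}\sigma_{e'}\ell_{e'}^2$, which gives the $\infty$-norm bound. Dividing the displayed inequality by $\sigma_e$ and summing over $e$ gives the $\tau$-norm bound.

For (b), multiply the first identity by $\phi_{e,l}$ and sum. The terms $\sigma_{\nu,e}a_{\nu,e,l}\phi_{e,l}^2$ cancel, and the result is at least
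$$\eta\sum_e\tau_e|\phi_e|^2+\sum_\nu\big[2t_\nu^\top J_\nu t_\nu-(1-\eta)t_\nu^\top J_\nu\chi\big].$$
Multiply the second identity by $\frac{1-\eta}2\chi_e$ and sum. Since $\sum_\nu J_\nu\preceq\operatorname{Diag}(\tau)$, the result is at least
$$\frac{\eta(1-\eta)}2\sum_e\tau_e\chi_e^2+(1-\eta)\sum_\nu t_\nu^\top J_\nu\chi.$$
The mixed terms cancel, so the total is at least $\frac\eta4\sum_e\tau_e|y_e|^2$. By (a), replacing the true weights with those of the view costs $\lesssim\epsilon_1\|y\|_\tau^2$. We used only $0\preceq J_\nu\preceq\operatorname{Diag}(\sigma_\nu)$, so the argument also applies to $\mathcal N^{\rm loc}$. ∎

Let $h^*=\tilde H^{-1}\mathcal C(r)=\mathbb Eh$. The *mean step* is line 7 with $h^*$ in place of $h$, with $\bar L_p^{-1}\tilde L_ph^*_p$ in place of $\varphi_p$, and with $\mu$ fixed. It changes $x$ by $\alpha(\bar\mu\bar w/\bar s)(-g^s+y^x)$ and $s$ by $\alpha\bar s\,y^s$, where
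$$y^x_{e,i}=\mathbf 1[i=i_e]\frac{\bar\tau_e\xi_e}{\bar w_{e,i}}+\frac{\bar s_{e,i}}{\bar w_{e,i}}\sum_p\pi_{p,i}\,\bar\gamma_{p,e}\,b_e^\top\bar L_p^{-1}\tilde L_ph_p^*,$$
$$y^s_{e,i}=-K\,\frac{\bar s_{e,i_e}\xi_e+b_e^\top(h^*_i-h^*_{i_e})}{\bar s_{e,i}}.$$
The corresponding model for the velocity of the residual is
$$\dot v=\big(-g^s+y^x+(\mathcal N(\dot s,\dot q))^x,\ \ y^s-\dot s,\ \ (\mathcal N(\dot s,\dot q))^q\big).$$

We measure progress by $\Pi=\sum_e\bar\tau_e|g_e|^2/\beta_{j(e)}$, where $j(e)$ is the class of $e$. Note that $\Pi\ge1/\beta$. Call $e$ *clipped* if $\beta_{j(e)}<\beta$. Every edge has $|g_e|<2\Xi$, and clipped edges have $|g_e|\ge\Xi\ge1$. For all $y$,
$$\sum_e\bar\tau_e|\Gamma_e|\,|y_e|\le\Pi\,(\|y\|_\tau+\|y\|_\infty).\tag{2}$$
Indeed, unclipped edges contribute at most $\|y\|_\tau/\beta$ by Cauchy–Schwarz. Clipped edges have $|\Gamma_e|\le|g_e|^2/\beta_{j(e)}$.

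**Lemma 3.4 (Descent).** We can choose $K,1/\vartheta,\Xi\lesssim1$ so that, for $\mathcal N$ as in Lemma 3.3, both norms of $\dot v$ and of each of its summands are $\lesssim1$, and $\langle\Gamma,\dot v\rangle\le-\Pi/\kappa^{O(1)}$.

*Proof.* Let $g'=(g^x,g^q)$ and $D^2=\|\xi\|_\tau^2+\|h^*\|_{\tilde H}^2$. By Lemma 3.2, $D\lesssim1$ and $\|y^x\|_\tau\lesssim D$. The definitions in line 4 give
$$\langle g^s,y^s\rangle=-K\Big(\sum_e\bar\tau_e\xi_e^2+\mathcal C(r)^\top h^*\Big)=-KD^2.$$
In $\langle g,\dot v\rangle$, the term $-\langle g^x,g^s\rangle$ from the primal step cancels the term $\langle g^s,g^x\rangle$ from $-\dot s$. Also $(\dot s,\dot q)=-g'+\vartheta(g^s,0)$. So Lemma 3.3 gives a number $\kappa_1\lesssim1$, independent of $K,\vartheta,\Xi$, with
$$\langle g,\dot v\rangle\le\kappa_1\|g'\|_\tau D-KD^2-\frac{\|g'\|_\tau^2}{\kappa_1}+\vartheta\kappa_1\|g'\|_\tau\|g^s\|_\tau-\frac{\vartheta\|g^s\|_\tau^2}{\kappa_1}.$$
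Take $K=\kappa_1^3$ and $\vartheta=1/(2\kappa_1^4)$. By the AM–GM inequality, the right side is at most $-\varsigma\|g\|_\tau^2$, where $\varsigma=1/(4\kappa_1^5)$.

Now remove from $\dot v$ all terms containing $h^*$ or $\mathcal N^{\rm far}$. The remaining block $\dot v^{\rm loc}_e$ depends only on $g_e$ and has size $\lesssim|g_e|$. The same calculation on one edge, with $D^2=\bar\tau_e\xi_e^2$, gives
$$\langle g_e,\dot v^{\rm loc}_e\rangle\le-\varsigma\bar\tau_e|g_e|^2.$$
By Lemmas 3.2 and 3.3, both norms of the removed terms are $\lesssim1$, independently of $\Xi$. This proves the norm bounds. It also shows that, for a sufficiently large $\Xi\lesssim1$, every clipped edge satisfies $\langle g_e,\dot v_e\rangle\le-\frac\varsigma2\bar\tau_e|g_e|^2$. Therefore
$$\langle\Gamma,\dot v\rangle=\frac1\beta\langle g,\dot v\rangle+\sum_{e\text{ clipped}}\Big(\frac1{\beta_{j(e)}}-\frac1\beta\Big)\langle g_e,\dot v_e\rangle\le-\frac\varsigma2\Pi.\qquad∎$$

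**Lemma 3.5 (Sampling).** W.h.p. $\|\tilde r_p-r_p\|_{\bar L_p^{-1}}=\tilde O(n^{1/8})$. If $\|z_p\|_{\bar L_p}\le1$ for all $p$, then $\sum_pz_p^\top(\tilde r_p-r_p)$ is a sum of independent mean-zero terms of size $\lesssim\sqrt n/N$, with total variance $\lesssim1/N$.

*Proof.* Only edges with $\mathrm{pr}_e<1$ contribute. For these,
$$\frac{\bar\tau_e|g_e|}{\mathrm{pr}_e}\le\frac{\sqrt n}N,\qquad\frac{\bar\tau_e|g_e|^2}{\mathrm{pr}_e}\le\frac1N.$$
By Lemma 3.2, $\|f_{p,e}b_e\|_{\bar L_p^{-1}}=O(\bar\tau_e|g_e|)$. So the vector sum has total variance $O(W/N)=\tilde O(n^{1/4})$, and (F4) gives the first claim.

Let $y_e=\sum_p|b_e^\top z_p|/\bar\psi_{p,e}$. Both norms of $y$ are $\lesssim1$, and $|\sum_pf_{p,e}b_e^\top z_p|=O(\bar\tau_e|g_e|y_e)$. The two displayed bounds now give the second claim. ∎

### 3.3 Proof of Theorem 3.1

Let $\Phi$ be the sum of $\exp(\lambda t)+\exp(-\lambda t)$ over all entries $t$ of $v$. If $\Phi\le\exp(\Lambda^2)$, the state is centered. Consider an iteration that starts in a centered, bounded state.

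Since $\lambda\epsilon_1=\epsilon_0$, at every point whose entries are within $O(\epsilon_1)$ of $\bar v$ we have, entrywise,
$$\nabla\Phi/\lambda=(1\pm O(\epsilon_0))\,\bar{\mathsf w}\Gamma\pm O(1).\tag{3}$$
Applying (2) with $|y_e|=1$ gives $\Phi\lesssim\sqrt W\,\Pi$. We split the iteration into three parts.

**Mean step.** Move $x,s,\ln\hat s,\ln q$ linearly along the mean step. Suppose that so far the entries of $v,\ln\hat s,\ln w,\ln\tau$ have moved by at most $\epsilon_1$. Then the derivative of $v$ equals $\alpha\dot v$, with $\mathcal N$ taken at the current point, except that each summand is multiplied entrywise by factors $1\pm O(\epsilon_0)$. These factors are $1+v^x$, $1+v^s$, and ratios between the view and the state.

By Lemmas 3.3 and 3.4, all four quantities move at rate $\lesssim\alpha=\epsilon_1^2$. By continuity, the supposition holds along the whole step. This proves (iii). Moreover, (2), (3) and Lemma 3.4 show that $\Phi$ changes by at most
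$$-\lambda\alpha\Pi/\kappa^{O(1)}+n^2.$$
The term $n^2$ covers the additive error in (3), because $\lambda\alpha=\epsilon_0\epsilon_1$.

**Noise.** Next replace $h^*$ by $h$ and $\bar L_p^{-1}\tilde L_ph_p^*$ by $\bar L_p^{-1}r'_p$. This affects only $x$ and $s$, in which $v$ is affine. By Lemma 3.2, each entry of $v$ changes by a linear function of $(\tilde r_p-r_p)_p$ whose absolute value is $\lesssim\alpha\max_p\|\tilde r_p-r_p\|_{\bar L_p^{-1}}$.

Lemma 3.5 and (F4) therefore apply. W.h.p. each entry changes by at most $\epsilon_1$. The expected increase of $\Phi$ is
$$\lesssim\lambda^2\alpha^2\Phi/N\lesssim\lambda^2\alpha^2\sqrt W\,\Pi/N\lesssim\epsilon_0\lambda\alpha\Pi,$$
where the last step uses $\sqrt W\lesssim\sqrt n/\epsilon_1$.

**Excess and path parameter.** By line 6,
$$\varphi_p-\bar L_p^{-1}r'_p=\bar L_p^{-1}(\iota_p^+-\iota_p)/(\alpha\bar\mu).$$
This vector has $\bar L_p$-norm $O(\epsilon_0)$, since consecutive views agree up to constant factors. With Lemmas 3.2 and 3.5, this proves (ii).

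This correction and the update of $\mu$ together change $v$ by a vector whose two norms are $\lesssim\epsilon_0\alpha$. When the noise is at most $\epsilon_1$, (2) and (3) bound the increase of $\Phi$ by $\kappa^{O(1)}\epsilon_0\lambda\alpha\Pi+n^2$. This bound is deterministic, so $\varphi_p$ may depend on the sample.

**Conclusion.** By the choice of $\epsilon_0$, the gain from the mean step exceeds both losses proportional to $\Pi$. Stop the process, and replace $\Phi$ by $0$ from then on, once a high-probability event fails or after a state that is not centered or not bounded. Then $\mathbb E\Phi$ grows by $O(n^2)$ per iteration. Initially $\Phi\lesssim n^2$, and the extra change of $s$ multiplies $\Phi$ by at most $3$. So $\mathbb E\Phi\le\Delta^3$ throughout. Markov's inequality at $\exp(\Lambda^2)$ and a union bound prove (i). ∎

## 4 Inverse Maintenance

A *fresh sample* keeps each edge independently with probability $\mathrm{pr}'_e=\min\{1,c\Lambda\bar\tau_e\}$, for a large constant $c$.

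**Theorem 4.1.** Suppose that the states are bounded and satisfy the conclusions of Theorem 3.1, and that fresh samples are available. W.h.p. we can maintain Laplacians $\tilde L_p$ with $\tilde O(n)$ edges that satisfy line 2 with $A=\Lambda^{O(1/\delta)}$. In each iteration we can also apply $\tilde H^{-1}$ to a vector with $\tilde O(n^{3/4})$ nonzeros. The total time for $\tilde O(\sqrt n)$ iterations is $\tilde O(n^{\delta+o(1)}\mathcal T(n))$. The states may depend on all earlier outputs.

### 4.1 Pruning

A *scaled graph* $F$ is a multiset of edges $f$, each with a weight $\mathrm{wt}(f)>0$ and a scale $\rho_f\in\mathcal R$. Put
$$\mathcal L^\rho(F)=\sum_{f\in F}\frac{\mathrm{wt}(f)}{\max\{\rho,\rho_f\}^2}\,b_fb_f^\top.$$
Write $F\preceq_aF'$ if $\mathcal L^\rho(F)\preceq a\,\mathcal L^\rho(F')$ for all $\rho\in\mathcal R$. Unions are unions of multisets.

**Lemma 4.2 (Pruning).** Let $F,F'$ have $\tilde O(n)$ edges, with weights in $[\Delta^{-O(1)},\Delta^{O(1)}]$, and let $F'$ be connected. Let $1\le a\le\Delta$. Suppose that $F\preceq_aF'\cup S$ for some $S$, which the algorithm need not know. In $\tilde O(n)$ time we can w.h.p. find $R\subseteq F$ with
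$$\mathrm{wt}(R)=O(a\Lambda^4\,\mathrm{wt}(S)),\qquad F\setminus R\preceq_{O(a\Lambda^2)}F'.$$

*Proof.* We treat each scale $\rho$ separately. Let $F_\rho$ be the edges of scale $\rho$ that have not yet been removed, and put
$$P=\sum_{f\in F_\rho}\mathrm{wt}(f)b_fb_f^\top,\qquad Q=\rho^2\mathcal L^\rho(F').$$
By assumption, $P\preceq a(Q+L_S)$ for a Laplacian $L_S$ of total conductance at most $\mathrm{wt}(S)$.

**Truncation.** We claim that for every $Y\succeq0$,
$$\sum_{f\in F_\rho}\mathrm{wt}(f)\big(1-\exp(-b_f^\top Yb_f)\big)\le a\big(\operatorname{tr}(QY)+\mathrm{wt}(S)\big).\tag{4}$$
Choose points $z_v$ with $z_o=0$ and $|z_v-z_{v'}|^2=b_f^\top Yb_f$ for $f=(v,v')$. The Gaussian kernel is positive semidefinite [Sch38]. So there are points $z'_v$, with $z'_o=0$, whose squared distances are $1-\exp(-|z_v-z_{v'}|^2)$. Apply $P\preceq a(Q+L_S)$ to each coordinate of $z'$ and sum. Then bound $1-\exp(-t)$ by $t$ on the edges of $Q$ and by $1$ on the edges of $S$. This proves (4).

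**Filtering.** Let $j=\lceil\Lambda\rceil$, and let $a'=c'a\Lambda$ for a large constant $c'$. Define
$$X=Q^{-1/2}PQ^{-1/2},\qquad Y=Q^{-1/2}X^{2j}Q^{-1/2},\qquad \ell_f=b_f^\top Yb_f.$$
Let $\Psi=\operatorname{tr}X^{2j+1}=\sum_f\mathrm{wt}(f)\ell_f$. We have $\ell_f=\|Q^{-1}(PQ^{-1})^jb_f\|_Q^2$. By (F1) and (F3), all $\ell_f$ can be estimated within a factor $2$ in $\tilde O(n)$ time.

If the resulting estimate of $\Psi$ is at most $2n(a')^{2j+1}$, we stop. In that case $P\preceq O(a')Q$. Otherwise $\Psi\ge n(a')^{2j+1}$, and Hölder's inequality gives
$$\operatorname{tr}(QY)=\operatorname{tr}X^{2j}\le\Psi\,(n/\Psi)^{1/(2j+1)}\le\Psi/a'.$$

Group the edges by their estimated $\ell_f$, in powers of two. Edges with $\ell_f\le\Psi/(4\,\mathrm{wt}(F))$ contribute at most $\Psi/4$ to $\Psi$, and the others lie in $O(\Lambda)$ groups. So we can find a group $R'$ and a number $\ell$ such that $\ell_f\ge\ell$ on $R'$ and $\ell\,\mathrm{wt}(R')=\Omega(\Psi/\Lambda)$. Applying (4) to $Y/\ell$ gives
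$$\tfrac12\mathrm{wt}(R')\le O(a\Lambda/a')\,\mathrm{wt}(R')+a\,\mathrm{wt}(S).$$
For large $c'$, this implies $\mathrm{wt}(R')\le4a\,\mathrm{wt}(S)$. We remove $R'$ and repeat.

**Number of rounds.** Let $X'\preceq X$ be the matrix after the removal. For a unit eigenvector $z$ of $X'$ with eigenvalue $t$, Jensen's inequality gives $z^\top X^{2j}z\ge(z^\top Xz)^{2j}\ge t^{2j}$. Hence
$$\operatorname{tr}(X')^{2j+1}\le\operatorname{tr}(X'X^{2j})=\Psi-\sum_{f\in R'}\mathrm{wt}(f)\ell_f\le(1-\Omega(1/\Lambda))\Psi.$$
Initially $\Psi\le\Delta^{O(j)}$, so there are $O(\Lambda^3)$ rounds. Summing over the $O(\Lambda)$ scales gives the bound on $\mathrm{wt}(R)$.

**Combining scales.** For any $\rho'\in\mathcal R$, put $t=\min\{1,\rho^2/\rho'^2\}$. Then $\mathcal L^{\rho'}(F_\rho)=t\,\mathcal L^\rho(F_\rho)$. Comparing edge by edge shows $t\,\mathcal L^\rho(F')\preceq\mathcal L^{\rho'}(F')$. Thus $F_\rho\preceq_{O(a')}F'$, and summing over $\rho$ finishes the proof. ∎

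### 4.2 Proof of Theorem 4.1

Fix a pair $p$. Let $G_t$ be the scaled graph in iteration $t$ with weights $\bar\tau_e$ and scales $\rho_e\le\bar\psi_{p,e}<2\rho_e$. Then $\mathcal L^{1/\Delta}(G_t)$ is within a factor $4$ of $\bar L_p$.

By Lemma 3.2(a), edge $e$ has leverage score $O(\bar\tau_e)$ in every $\mathcal L^\rho(G_t)$. Give the edges of a fresh sample $F$ the weights $\bar\tau_e/\mathrm{pr}'_e$. By (F2), w.h.p. $F\preceq_2G_t\preceq_2F$. Moreover, $F$ has $\tilde O(n)$ edges, each of weight $\Omega(1/\Lambda)$.

**Few edges change, by weight.** Let $0\le t-t_0\le B$. Let $S$ be the set of edges for which $q_e$ or some $\hat s_{e,i}$ differs by more than a factor $2$ between iterations $t_0$ and $t$. Let $m_e=\alpha|(\dot s_e,\dot q_e)|$ be the movement of $e$ in one iteration. By Theorem 3.1, $m_e\le1/100$ and $\sum_eq_em_e^2\le1$.

For $e\in S$, consider the iterations from $t_0$ until the total movement of $e$ first reaches $1/2$. During these, $q_e\ge\exp(-1/2)q_e(t_0)$. So the sum of $\sqrt{q_e}\,m_e$ over all iterations from $t_0$ to $t$ is at least $\sqrt{q_e(t_0)}/3$. The triangle inequality in $\ell_2$ gives $\sum_{e\in S}q_e(t_0)\le9B^2$. Running time backwards gives the same bound for $q_e(t)$. Hence
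$$G_{t_0}\preceq_{O(1)}G_t\cup S_0,\qquad G_t\preceq_{O(1)}G_{t_0}\cup S_1\tag{5}$$
for scaled graphs $S_0,S_1$ of weight $O(B^2)$.

**Repair.** Suppose that $T\preceq_aG_{t_0}\preceq_aT$, and that $T$ has $\tilde O(n)$ edges, each of weight $\Omega(1/\Lambda)$. Draw a fresh sample $F$ of $G_t$. By (5), $T\preceq_{O(a)}F\cup S_0$. Lemma 4.2 yields $R_1\subseteq T$ such that $T_1=T\setminus R_1$ satisfies $T_1\preceq_{O(a\Lambda^2)}F$.

Again by (5), $F\preceq_{O(a)}T_1\cup R_1\cup S_1$. Let $a''=O(a\Lambda^2)$ be the factor that Lemma 4.2 guarantees for this relation. Let $F^-$ be $F$ with its weights divided by $2a''$; it serves to keep the target connected. Apply the lemma to $F$ and $T_1\cup F^-$, with $R_1\cup S_1$ as the unknown set. We obtain $R_2\subseteq F$ such that, for all $\rho$,
$$\mathcal L^\rho(F)\preceq a''\mathcal L^\rho(T_1)+\tfrac12\mathcal L^\rho(F)+\mathcal L^\rho(R_2).$$
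So $T'=T_1\cup R_2$ satisfies $T'\preceq_{O(a\Lambda^2)}G_t\preceq_{O(a\Lambda^2)}T'$. It differs from $T$ in $a^2\Lambda^{O(1)}B^2$ edges, because all edges have weight $\Omega(1/\Lambda)$. The repair takes $\tilde O(n)$ time. Its correctness depends only on fresh random bits, so adaptivity is harmless.

**Levels.** Choose powers of two $1=B_0\le B_1\le\dots\le B_d$ with $d=O(1/\delta)$ such that
$$B_1=\Theta(n^{3/8}),\qquad B_d=\Theta(\sqrt n),\qquad B_{i+1}\le2n^\delta B_i\quad(i\ge1).$$
For each pair we keep scaled graphs $T^{(d)},\dots,T^{(0)}$. In iteration $t$, we recompute every $T^{(i)}$ for which $B_i$ divides $t$, in decreasing order of $i$. The graph $T^{(d)}$ is a fresh sample. For $i<d$, the graph $T^{(i)}$ is the repair of $T^{(i+1)}$, which is less than $B_{i+1}$ iterations old.

We set $\tilde L_p=\mathcal L^{1/\Delta}(T^{(0)})$. Each level loses a factor $O(\Lambda^2)$, so $A=\Lambda^{O(1/\delta)}$.

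**Complexity.** Let $H_i$ be the matrix $\tilde H$ built from the graphs of level $i$. Then $H_i-H_{i+1}=\mathbf U\mathbf D\mathbf U^\top$, where $\mathbf D$ is diagonal and invertible, and $\mathbf U$ has $\tilde O(B_{i+1}^2)$ columns of the form $\pi_p\otimes b_e$. With $X=H_{i+1}^{-1}$, the Woodbury identity reads
$$H_i^{-1}=X-X\mathbf U(\mathbf D^{-1}+\mathbf U^\top X\mathbf U)^{-1}\mathbf U^\top X.$$

We store $H_i^{-1}$ explicitly for $i\ge1$. Level $d$ is inverted from scratch $\tilde O(1)$ times. For $1\le i<d$, choose $\theta\in[3/4,1]$ with $B_{i+1}^2=\Theta(n^\theta)$. Level $i$ is recomputed $\tilde O(n^{\delta+(1-\theta)/2})$ times, each in time $\tilde O(n^{\omega(1,1,\theta)+o(1)})$. The exponent $\omega(1,1,\theta)-\theta/2$ is convex in $\theta$, so the worst case is $\theta=3/4$ or $\theta=1$. The total is $\tilde O(n^{\delta+o(1)}\mathcal T(n))$.

At level $0$ we apply the identity to the given sparse vector without forming $H_0^{-1}$. Each column of $\mathbf U$ has at most four nonzeros, so this takes $\tilde O(n^{7/4}+n^{3\omega/4+o(1)})$ time per iteration. Since $3\omega/4+1/2\le\omega$, the total is within the claimed bound. ∎

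## 5 Vector Maintenance

**Theorem 5.1.** Suppose that the states are bounded and satisfy the conclusions of Theorem 3.1. W.h.p. we can carry out $\tilde O(\sqrt n)$ iterations of Algorithm 1 in $\tilde O(n^{9/4+o(1)})$ time. This excludes the work of Theorem 4.1 but includes its fresh samples.

*Proof.* We split the iterations into *epochs* of length at most $\lceil n^{1/4}\rceil$. At the start of an epoch we write down the state and estimate all leverage scores up to $\approx_\alpha$ by (F3). This gives a view with error $O(\alpha)$. The value $\bar\mu$ stays fixed during the epoch, in which $\ln\mu$ moves by $O(\alpha)$.

Initially all edges are *passive*. A passive edge keeps its part of the view, and hence its class. Once an edge becomes *active*, it stays active until the epoch ends. We update its state explicitly and recompute its view in every iteration.

**Implicit representation.** Let $\beta_j^\Sigma$, $h^\Sigma$ and $\varphi_p^\Sigma$ be the sums of $\beta_j$, $h$ and $\varphi_p$ over the epoch so far. For a passive edge, the updates of $x_e,s_e,\ln\hat s_e,\ln q_e$ are fixed linear functions of $(\beta_j,h,\varphi)$. So its state can be recovered from these sums in $\tilde O(1)$ time.

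There are $O(\Lambda^2)$ classes. For each class we store $\sum\bar\tau_e|\Gamma_e|^2$ over its passive edges, and their contribution to $r_p$ when $\beta_j=1$. An activated edge is subtracted from these totals. We can then compute $\beta$ and all $r_p$ exactly, in $\tilde O(n)$ time plus $\tilde O(1)$ per active edge.

We also bucket the passive edges by class and by $\lfloor\log_2\bar\tau_e\rfloor$. All our sampling probabilities vary by only a constant factor within a bucket. Uniform sampling followed by rejection therefore draws any of our samples in time $\tilde O(1)$ per sampled or active edge.

**Activation.** After each iteration we activate passive edges by three tests, in this order.

- **(T1)** Activate all edges of class $j$ if $2^j\beta_j^\Sigma>1$.
- **(T2)** Activate $e$ if $|b_e^\top h_p^\Sigma|$ or $|b_e^\top\varphi_p^\Sigma|$ exceeds $\bar\psi_{p,e}$ for some $p$.
- **(T3)** Activate $e$ if it is reported by the resistance test below.

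For an edge that is not activated by (T1) or (T2), the values $x_e,s_e,\hat s_e,q_e$ have changed by a relative amount $\lesssim\alpha$ during the epoch.

For (T3), fix a layer $\nu$. We keep *lazy conductances* $\check\gamma$, equal to $\gamma_\nu$ at the start of the epoch. After (T1), for every active edge, we multiply $\check\gamma_e$ by the factor by which $\gamma_{\nu,e}$ changed in the current iteration. By (T1), the changes we skip are small in total: $|\ln(\check\gamma_e/\gamma_{\nu,e})|\lesssim\alpha$. So the lazy leverage scores $\check\sigma$ agree with $\sigma_\nu$ up to relative error $\lesssim\alpha$.

Let $\check L$ and $\check L^+$ be the lazy Laplacians before and after the update. Put
$$D=\frac1\alpha\operatorname{Diag}(\check\gamma^+/\check\gamma-1),\qquad Y=D\operatorname{Diag}(\check\gamma)^{1/2}\mathbf B.$$
Then $|D_{ee}|\lesssim|g_e|$, and only active edges have $D_{ee}\ne0$. By (F2), sample a Laplacian $\hat L\approx_{n^{-1/4}}\check L$ with $\tilde O(n^{3/2})$ edges. For $O(\Lambda)$ independent standard Gaussian vectors $\chi$, compute $z=\hat L^{-1}Y^\top\chi$. The test reports $e$ if $|b_e^\top z|>n^{-1/4}\bar\psi_{\nu,e}$ for one of them.

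**Correctness of the view.** Suppose that $e$ remains passive. The number $b_e^\top z$ is Gaussian with standard deviation $\|Y\hat L^{-1}b_e\|_2$. So w.h.p. this norm is at most $2n^{-1/4}\bar\psi_{\nu,e}$. By Lemma 3.2(a), replacing $\hat L$ with $\check L$ changes the norm by $\lesssim n^{-1/4}\bar\psi_{\nu,e}$.

The identity $\check L^{-1}-(\check L^+)^{-1}=\check L^{-1}(\check L^+-\check L)(\check L^+)^{-1}$ and Cauchy–Schwarz now give
$$|\check\sigma_e^+-\check\sigma_e|\le\check\gamma_e\,\alpha\,\|Y\check L^{-1}b_e\|_2\cdot O(\bar\psi_{\nu,e})\lesssim\alpha n^{-1/4}\bar\tau_e.$$
Over the whole epoch, $\sigma_{\nu,e}$ thus changes by $\lesssim\alpha\bar\tau_e$. Consequently $\tau_e$ and $w_e$ change by a relative amount $\lesssim\alpha$. Since $\alpha=\epsilon_1^2$, the view of $e$ is still valid.

For the active edges, we estimate $\check\sigma^+$ up to $\approx_\alpha$ using (F2) and (F3). The previous $\bar\tau$ is a valid bound for sampling, up to a constant factor. These estimates and the exact state give a valid view.

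**Number of active edges.** Measure activated edges by their weights $\bar\tau_e$ at the start of the epoch.

- An edge activated by (T1) has $\sum_t|g_e(t)|>1$. By the triangle inequality for $\|\cdot\|_\tau$, such edges have total weight $O(\sqrt n)$.
- For (T2), Theorem 3.1(ii) and the triangle inequality give
$$\sum_{e\text{ passive}}\bar\tau_e\big(b_e^\top h^\Sigma_p/\bar\psi_{p,e}\big)^2=\tilde O\big((n^{1/4}n^{1/8})^2\big)=\tilde O(n^{3/4}),\tag{6}$$
and likewise for $\varphi_p^\Sigma$. The same argument, with each edge's sum stopped at its activation, bounds the weight activated by (T2) by $\tilde O(n^{3/4})$.
- In (T3), $\mathbb E\|z\|_{\check L}^2=O(\sum_e\check\sigma_eD_{ee}^2)\lesssim1$. As $z$ is Gaussian, w.h.p. $\|z\|_{\check L}^2=\tilde O(1)$. Each iteration therefore activates weight $\tilde O(\sqrt n)$, and an epoch activates weight $\tilde O(n^{3/4})$.

Every edge has $\bar\tau_e\ge1/n$. So at most $\tilde O(n^{7/4})$ edges become active in an epoch.

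We implement (T2) and (T3) by (F5), with multipliers $1/\bar\psi_{p,e}$ or $1/\bar\psi_{\nu,e}$ on passive edges and $0$ on active edges. The energy bounds above and $\bar\tau_e\ge1/n$ show that each query takes $\tilde O(n^{7/4+o(1)})$ time.

**Choosing $\varphi_p$.** Let $\bar L_p^{\rm pas}$ be the part of $\bar L_p$ on passive edges. We store the excess as
$$\iota_p=\iota_p^{\rm expl}+\alpha\bar\mu\,\bar L_p^{\rm pas}\varphi_p^\Sigma.$$
When an edge is activated, its term moves to the explicit part.

We estimate $\bar L_p^{\rm pas}\varphi_p^\Sigma$ by sampling passive edges with probabilities $\min\{1,N'\bar\tau_e\}$ and rescaling. In the $\bar L_p^{-1}$-norm, the error terms have size $O(1/N')$ by (T2) and Lemma 3.2. Their total variance is $\tilde O(n^{3/4}/N')$ by (6). The hidden factors do not depend on $N'$. By (F4), a suitable $N'=\tilde O(n^{3/4})$ makes the error at most $\epsilon_0/4$. Call the resulting estimate of the excess $\tilde\iota_p$.

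The vector $y=r'_p-\tilde\iota_p/(\alpha\bar\mu)$ has $\bar L_p^{-1}$-norm $\tilde O(n^{1/8})$. By (F2), sample $\hat L_p$ with $\tilde O(n^{5/4})$ edges, accurately enough that $\|(\bar L_p\hat L_p^{-1}-\mathbf I)y\|_{\bar L_p^{-1}}\le\epsilon_0/4$. Set $\varphi_p=\hat L_p^{-1}y$. Then
$$\frac{\iota_p^+}{\alpha\bar\mu}=\frac{\iota_p-\tilde\iota_p}{\alpha\bar\mu}+(\bar L_p\hat L_p^{-1}-\mathbf I)y$$
has norm at most $\epsilon_0/2$, which satisfies line 6.

**Complexity.** Each iteration takes $\tilde O(n^{7/4+o(1)})$ time. The sample in line 5 has $\tilde O(n^{3/4})$ edges w.h.p., as Theorem 4.1 requires. Starting an epoch takes $\tilde O(n^{2+o(1)})$ time, and there are $\tilde O(n^{1/4})$ epochs. ∎

## 6 Multi-Commodity Flow Algorithm

### 6.1 Initial Point and Bounds on Primal and Dual

Give the ground edges capacity $U'=M^2\zeta_0$, and cost $Z=6n^2CU/\epsilon$ for every commodity $i\ge1$. Commodity $0$ has cost zero on all edges. Call this cost vector $c$.

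Every $\tilde O(1)$ parameter is at most $M^{O(1)}$. In this section the exponent in $M^{O(1)}$ is absolute and independent of $c_0$, so we may assume that all such quantities are at most $\sqrt\Delta$. As in [BZ23], we start with an artificial cost, follow the path backwards, and then switch costs.

**Lemma 6.1.** We can construct a cost vector $c'$ with entries at most $M^{O(1)}$, and a bounded state for $c'$ that satisfies the initial conditions of Theorem 3.1. Its flow $x^0$ has entries at least $1/(2k+2)$.

*Proof.* Start with $x^0_{e,i}=u_e/(k+1)$. Each commodity then misses its demand by at most $3nU$ at each vertex. Route the differences on ground edges, and compensate with commodity $0$. The result is feasible, and $x^0_{e,i}=(1\pm6/\zeta_0)u_e/(k+1)$. Set
$$\mu=1,\qquad q=\zeta,\qquad s_{e,i}=\hat s_{e,i}=c'_{e,i}=(k+1)\zeta_e/u_e.$$

Because $U'\ge nU$, the ground edges have the smallest value of $\psi_{\nu,e}$ in each layer. Call this value $\psi$. Their conductance is $\Omega(\zeta_0/\psi^2)$, and any two vertices are joined by at most two of them. So all effective resistances are $O(\psi^2/\zeta_0)$, and $\sigma_{\nu,e}=O(\zeta_e/\zeta_0)$.

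Thus $\tau_e$ and $w_{e,i}$ equal $\zeta_e$ up to relative error $\lesssim1/\zeta_0$. All entries of $v$ are $\lesssim\epsilon_1^2$ in absolute value, and hence at most $1/\lambda$. ∎

**Lemma 6.2.** Consider a centered, bounded state of the algorithm, for cost $c$ or $c'$, with $M^{-O(1)}\le\mu\le M^{O(1)}$. Then
$$x'_e=x_e-\sum_p\bar\gamma_{p,e}\,(b_e^\top\bar L_p^{-1}\iota_p)\,\pi_p$$
is feasible, $x'\approx_{1/10}x$, and $s^\top x'\le4(k+1)W\mu$. Moreover, $s_{e,i}\ge\mu/(2nU')$, and all entries of $\hat s$ and $q$ lie in $[M^{-O(1)},M^{O(1)}]$.

*Proof.* The correction removes the demand violation $\mathcal C(\iota)$. By line 6 and Lemma 3.2(b), its relative size is $\lesssim\epsilon_0\alpha$. Centrality then gives the bound on $s^\top x'$. It also gives $s_{e,i}\ge\mu\zeta_e/(2u_e)\ge\mu/(2nU')$.

Let $\tilde c$ be the current cost. By (1),
$$s^\top x^0=s^\top x'+\tilde c^\top(x^0-x')\le M^{O(1)}.$$
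Since $s>0$ and $x^0\ge1/(2k+2)$, this bounds $s$ from above. Finally, $\hat s\approx_{2\epsilon_0}s$ and $q\approx_{\epsilon_0}\tau$, where $1/n\le\tau_e\le W$. ∎

### 6.2 Implementing the IPM

*Proof of Theorem 1.2.* Start from the state of Lemma 6.1 and run Algorithm 1 with increasing $\mu$. By Lemma 6.2, once $\mu$ reaches a suitable value $M^{O(1)}$, we have $|c-c'|\le\hat s/\lambda$ entrywise. At that point replace $s$ by $s+c-c'$, which is a slack for $c$, and start a new epoch. This is the extra change allowed by Theorem 3.1. Then decrease $\mu$ until $4(k+1)W\mu\le\epsilon/4$. The two phases take $\tilde O(\sqrt W)=\tilde O(\sqrt n)$ iterations.

The hypotheses of Theorems 3.1, 4.1 and 5.1 hold together, by induction over the iterations. The two data structures use the guarantees of Theorem 3.1 only for steps already taken and for the current $r'_p$. Conversely, Theorem 3.1 uses only their outputs for the current iteration. Lemma 6.2 and Theorem 3.1(iii) show that each new state is bounded. The total time is $\tilde O(n^{\delta+o(1)}\mathcal T(n))$, and rescaling $\delta$ gives the stated bound.

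Let $x'$ be the feasible point of Lemma 6.2 at the end. Adding ground edges does not increase the optimum, so (1) gives $c^\top x'\le\mathrm{OPT}+\epsilon/4$. The cost on the original edges is at least $-n^2CU$, and $\mathrm{OPT}\le n^2CU$. Hence commodities $1,\dots,k$ send at most $(2n^2CU+1)/Z\le\epsilon/2$ units in total on ground edges. Removing this flow does not increase the cost, and it violates the demands by at most $\epsilon/2$.

We compute $x'$ with one Laplacian solve per pair. The solver's error preserves positivity and the capacity equations, and it changes the cost and the demands by less than $\epsilon/2$. We output the flows on the original edges. ∎

*Proof of Theorem 1.1.* For each source-sink pair $(s_i,t_i)$, add a vertex $a_i$ and edges $(t_i,a_i),(a_i,s_i)$ of capacity $nU$. The edge $(t_i,a_i)$ costs $-1$ for commodity $i$ and $+1$ for every other commodity. All other costs and all demands are zero. If $F^*$ is the maximum throughput, the minimum cost is at most $-F^*$. Apply Theorem 1.2 with error $\epsilon'=\epsilon/(2k+1)$ to obtain $f_1,\dots,f_k$.

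Consider any $s_i$–$t_i$ cut of the original graph, and put each $a_j$ on the side of $s_j$. The net flow of $f_i$ across this cut is at most $\epsilon'$ in absolute value. Among the new edges, only the edges $(t_j,a_j)$ can cross, and $(t_i,a_i)$ enters the source side. So $f_i$ sends at least $-c_i^\top f_i-\epsilon'$ out of the source side on original edges.

Round $f_i$ down to multiples of $\epsilon'/n^2$, and use the result as capacities on the original graph. A maximum $s_i$–$t_i$ flow for these capacities has value at least $-c_i^\top f_i-2\epsilon'$. It can be computed in $\tilde O(n^{2+o(1)})$ time [CKL+22]. The $k$ resulting flows are jointly feasible, and their total value is at least $F^*-(2k+1)\epsilon'=F^*-\epsilon$. ∎
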